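\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\newcommand{\fr}{\mathfrak}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\su}{\fr{su}}
\newcommand{\so}{\fr{so}}
\newcommand{\spp}{\fr{sp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\quo}{/\!/}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corol}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{The classification of compact geodesic orbit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the invariant geodesic orbit metrics on every homogeneous space $G/H$, where $G$ is a compact connected Lie group and $H$ is an arbitrary closed subgroup. Their dual quadratic forms are the positive elements of an explicit vector space, built from the invariant forms on the Lie algebra of $G$ and from nine types of simple ideals of the isotropy algebra. The classification carries over to noncompact semisimple groups. For an arbitrary Lie group $G$, we give a sharp inequality between the Killing forms of $G$ and $H$ under which all geodesic orbit metrics are naturally reductive. It holds whenever $H$ is abelian.
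\end{abstract}
\maketitle

\section{Introduction}

A Riemannian homogeneous space $(G/H,g)$ is a \emph{geodesic orbit space} (or \emph{g.o. space}) if each of its geodesics is an orbit of a one-parameter subgroup of $G$. The notion is due to Kowalski and Vanhecke \cite{KoVa}, and \cite{BeNi} is a general reference. Symmetric, normal homogeneous and naturally reductive spaces are g.o. spaces, but a g.o. space need not be naturally reductive \cite{Ka}. In this paper $G$ is connected, $H$ is compact, and all these properties refer to the given group $G$.

The known classifications for compact $G$ restrict either $G$ or $H$. They cover fibrations over irreducible symmetric spaces \cite{Ta}, flag manifolds \cite{AlAr}, spaces of positive Euler characteristic \cite{AlNi}, spaces with two isotropy summands \cite{ChNi} and Ledger--Obata spaces \cite{NiNi}, among others. Souris \cite{So} proved that if $G$ is compact semisimple and $H$ is abelian, then every g.o. metric is normal. Chen, Nikolayevsky and Nikonorov \cite{CNN} settled the case where $H$ is simple. Very recently, Chen, Chen, Yan and Zhu \cite{CCYZ} settled the case where $G$ is simple.

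Here we remove all restrictions on the compact pair $(G,H)$. Write its Lie algebras as $\fr h\subseteq\fr g=\fr z\oplus\fr g_1\oplus\cdots\oplus\fr g_k$, where $\fr z$ is the center and the $\fr g_j$ are simple. Fix an $\Ad$-invariant inner product $B$ on $\fr g$. Put $|X|^2=B(X,X)$ and $\fr m=\fr h^\perp$, and let $X_{\fr u}$ denote the orthogonal projection of $X$ to a subspace $\fr u$. An invariant metric has the form $g(X,Y)_o=B(AX,Y)$ on $\fr m$, and we describe it by its \emph{dual form}
\[q_g(X)=B(A^{-1}X,X),\qquad X\in\fr m.\]

A simple ideal $\fr s$ of $\fr h$ is called \emph{special} if it is contained in some $\fr g_j$ and $(\fr g_j,\fr s)$ is isomorphic to a pair in Table \ref{T1}. The table attaches to $\fr s$ a vector, some quadratic forms on $\fr g$, or both. Let $\fr v$ be the span of $\fr z$ and of the vectors attached to the special ideals.

\begin{table}[ht]
\caption{Special pairs. The vector $Z$ spans the center of the centralizer of $\fr s$ in $\fr g_j$. In rows 5 and 6, $\spp(1)$ and $\fr u(1)$ denote that centralizer, and $\epsilon\in\{0,1\}$ is the parity of $n$. In row 9, $\fr u_1,\fr u_2,\fr u_3$ are the three copies of $\so(7)$ that contain $\fr s$ and are permuted by triality.}\label{T1}
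\renewcommand{\arraystretch}{1.2}
\begin{tabular}{clllcl}
\hline
&$\fr g_j$&$\fr s$&Range&Vector&Forms\\ \hline
1&$\su(n+p)$&$\su(n)$&$1\le p<n$&$Z$&\\
2&$\so(2n)$&$\su(n)$&$n\ge5$ odd&$Z$&\\
3&$\mathrm E_6$&$\so(10)$&&$Z$&\\
4&$\su(2n+1)$&$\spp(n)$&$n\ge2$&$Z$&$|X_{\su(2n)}|^2$\\
5&$\spp(n+1)$&$\spp(n)$&$n\ge1$&&$|X_{\spp(1)}|^2$\\
6&$\so(2n+1)$&$\su(n)$&$n\ge3$&&$|X_{\so(2n)}|^2-\frac{\epsilon}{n}|X_{\fr u(1)}|^2$\\
7&$\so(8+p)$&$\fr{spin}(7)$&$1\le p\le3$&&$|X_{\so(8)}|^2$\\
8&$\so(9)$&$\mathrm G_2$&&&$|X_{\so(7)}|^2$\\
9&$\so(8)$&$\mathrm G_2$&&&$|X_{\fr u_1}|^2,\ |X_{\fr u_2}|^2,\ |X_{\fr u_3}|^2$\\ \hline
\end{tabular}
\end{table}

\begin{theorem}\label{main}
Let $G$ be a compact connected Lie group and let $H$ be a closed subgroup. An invariant metric $g$ on $G/H$ is geodesic orbit if and only if $q_g$ is the restriction to $\fr m$ of a form
\begin{equation}\label{form}
\sum_{j=1}^k c_j|X_{\fr g_j}|^2+\beta(X_{\fr v})+\sum_{\fr s\ \mathrm{special}}f_{\fr s}(X).
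\end{equation}
Here $c_j\in\R$, $\beta$ is an arbitrary quadratic form on $\fr v$, and $f_{\fr s}$ is a linear combination of the forms attached to $\fr s$. If $H$ is connected, every form \eqref{form} that is positive definite on $\fr m$ arises from such a metric.
\end{theorem}

A compact g.o. manifold is a g.o. space of its connected isometry group, which is compact, so the theorem accounts for all of these manifolds. The pairs in Table \ref{T1}, and the g.o. metrics on the corresponding spaces, are those of \cite{CNN}. The content of Theorem \ref{main} is that they produce every example, however $\fr h$ links the factors of $\fr g$. The term $\beta$ does couple different factors. For instance, the g.o. metrics on $SU(3)^k/SU(2)^k$ depend on $k+k(k+1)/2$ parameters, whereas for simple $G$ there are at most three \cite{CCYZ}.

The theorem of Souris is the case of abelian $\fr h$ in the next statement.

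\begin{corol}\label{nospecial}
Let $G$ be compact and assume that $\fr h$ has no special ideal. Then every g.o. metric on $G/H$ is naturally reductive. If, in addition, $G$ is semisimple and $\fr h$ projects onto none of the $\fr g_j$, then every g.o. metric is normal.
\end{corol}

The classification also applies to noncompact semisimple groups. In this case $B$ denotes the negative of the Killing form, $\fr m$ and $q_g$ are defined as before, and $\fr h$ lies in a compact dual $\fr g^*\subset\fr g^{\C}$ of $\fr g$.

\begin{corol}\label{noncompact}
Let $G$ be a connected semisimple Lie group and let $H$ be a compact subgroup. An invariant Riemannian metric $g$ on $G/H$ is geodesic orbit if and only if the complexification of $q_g$ is the restriction to $\fr m^{\C}$ of a form \eqref{form} for the pair $(\fr g^*,\fr h)$, with complex coefficients.
\end{corol}

Our second theorem needs no assumption on $G$. Let $\kappa_{\fr g}$ denote the negative of the Killing form of $\fr g$. We call a simple ideal $\fr s$ of $\fr h$ \emph{large} if $\kappa_{\fr g}(x,x)<2\kappa_{\fr s}(x,x)$ for all non-zero $x\in\fr s$.

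\begin{theorem}\label{index}
Let $G$ be any connected Lie group and let $H$ be a compact subgroup such that $\fr h$ has no large ideal. Then an invariant metric on $G/H$ is geodesic orbit if and only if it is naturally reductive. In particular, this holds whenever $\fr h$ is abelian. The constant $2$ in the definition of a large ideal cannot be lowered.
\end{theorem}

We do not classify the g.o. spaces for which $G$ is neither compact nor semisimple and $\fr h$ has a large ideal. The general g.o. nilmanifold belongs to this remaining case.

\subsection{Overview of the approach}

The g.o. condition says that a certain quadratic vector field on $\fr m$ is tangent to the $H$-orbits. Solving this condition gives a rational geodesic graph. In Section \ref{graphs} we show that the graph has no poles when there is no large ideal, and is therefore linear. This is a statement of the type proved by Dixmier for adjoint representations \cite{Di} (see also \cite{Pa}). The method of inspecting slices along strata of codimension one goes back to Schwarz \cite{Sch}, and the comparison of trace forms to Andreev, Vinberg and Elashvili \cite{AVE}.

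For compact $G$, a large ideal lies in a single simple factor of $\fr g$, and the possible pairs were listed by Losev \cite{Lo}. We study them in Section \ref{large}. In Section \ref{reduction} we show that this factor can be removed, leaving at most a copy of $\R$ or $\spp(1)$ in its place. Theorem \ref{main} then follows by induction in Section \ref{proof}. The linearity of the g.o. condition in the dual form, and the passage to the normalizer of an ideal of $\fr h$, are also used for simple $G$ in \cite{CCYZ}. A similar normalizer step occurs in \cite{Lo}. Our proofs do not rely on any of the earlier classifications of g.o. spaces.

\section{Preliminaries}

\subsection{Geodesic graphs and naturally reductive metrics}

Let $\fr g=\fr h\oplus\fr m$ be an $\Ad_H$-invariant decomposition. The metric $g$ is \emph{naturally reductive} if this decomposition can be chosen so that $g([X,Y]_{\fr m},X)_o=0$ for all $X,Y\in\fr m$.

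\begin{prop}[\cite{KoVa}, \cite{Sz}]\label{geolemma}
The metric $g$ is geodesic orbit if and only if there is a map $\xi:\fr m\to\fr h$, called a geodesic graph, such that
\begin{equation}\label{KV}
g([X+\xi(X),Y]_{\fr m},X)_o=0\quad\text{for all }X,Y\in\fr m.
\end{equation}
It is naturally reductive if and only if $\xi$ can be chosen linear and $\Ad_H$-equivariant.
\end{prop}

Suppose that $G$ is compact or semisimple, with $B$ and $\fr m=\fr h^\perp$ as in the introduction. Then \eqref{KV} says that $[X+\xi(X),AX]$ has zero $\fr m$-component. Its $\fr h$-component vanishes because $A$ is symmetric and equivariant. Put $C=A^{-1}$ and replace $X$ by $CX$. We see that $g$ is geodesic orbit if and only if
\begin{equation}\label{GO}
[CX,X]\in[\fr h,X]\quad\text{for all }X\in\fr m.
\end{equation}
Equivalently, for each $X\in\fr m$ some element of $CX+\fr h$ commutes with $X$.

\begin{prop}\label{Kostant}
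Let $G$ be compact. Then $g$ is naturally reductive if and only if $q_g$ is the restriction of an $\Ad$-invariant quadratic form on $\fr g$, that is, of a form $\sum c_j|X_{\fr g_j}|^2+\beta(X_{\fr z})$.
\end{prop}

\begin{proof}
Suppose that $q_g(X)=B(\Phi X,X)$ with $\Phi$ symmetric and $\Ad$-equivariant. Then $[\Phi X,X]=0$ and $\Phi X=CX+(\Phi X)_{\fr h}$ for $X\in\fr m$. Hence $X\mapsto(\Phi AX)_{\fr h}$ is a linear equivariant geodesic graph.

Conversely, let $g$ be naturally reductive with respect to a complement $\widetilde{\fr m}$. After dividing by the largest ideal of $\fr g$ contained in $\fr h$, we may assume that the action is almost effective. By Kostant's theorem (\cite{Kos}, \cite{DaZi}), the ideal $\widetilde{\fr g}=\widetilde{\fr m}+[\widetilde{\fr m},\widetilde{\fr m}]$ carries an invariant non-degenerate symmetric form $Q$ which equals $g$ on $\widetilde{\fr m}$ and satisfies $Q(\fr h\cap\widetilde{\fr g},\widetilde{\fr m})=0$. Define $\Phi:\fr g\to\widetilde{\fr g}$ by $Q(\Phi X,Y)=B(X,Y)$ for $Y\in\widetilde{\fr g}$. This map is symmetric and equivariant. For $X\in\fr m$, the vector $\Phi X$ lies in $\widetilde{\fr m}$ and represents the functional $B(X,\cdot)$ on $\fr g/\fr h$. The squared $g$-norm of this functional is $q_g(X)$, so $q_g(X)=Q(\Phi X,\Phi X)=B(\Phi X,X)$.
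\end{proof}

\subsection{The space of g.o. forms}

\begin{definition}
For $G$ compact, $\Q(\fr g,\fr h)$ is the vector space of all quadratic forms $q(X)=B(CX,X)$ on $\fr m$, not necessarily definite, whose symmetric endomorphism $C$ satisfies \eqref{GO}.
\end{definition}

\begin{lemma}\label{tangent}
Let a compact connected Lie group act linearly on $V$, and let $U$ be a polynomial vector field on $V$. The following are equivalent: \emph{(i)} $U$ is tangent to the orbits at a dense set of points; \emph{(ii)} $U$ annihilates all invariant polynomials; \emph{(iii)} $U$ is tangent to the orbits everywhere.
\end{lemma}

\begin{proof}
Only (ii)$\Rightarrow$(iii) needs an argument. Invariant polynomials separate the orbits, so under (ii) every integral curve of $U$ stays in one orbit.
\end{proof}

\begin{lemma}\label{basic}
\emph{(i)} Every $q\in\Q(\fr g,\fr h)$ is $\fr h$-invariant.

\emph{(ii)} If $\fr h\subseteq\fr k$, restriction to $\fr k^\perp$ maps $\Q(\fr g,\fr h)$ into $\Q(\fr g,\fr k)$.

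\emph{(iii)} It suffices to check \eqref{GO} on a dense subset of $\fr m$.
\end{lemma}

\begin{proof}
Let $F\in CX+\fr h$ commute with $X$. For $x\in\fr h$ we have $[x,X]\in\fr m$, so $B(CX,[x,X])=B(F,[x,X])=0$. This gives (i). Part (ii) holds because $F\in(CX)_{\fr k^\perp}+\fr k$. Part (iii) is Lemma \ref{tangent} for $U(X)=[CX,X]$, which takes values in $\fr m$ by continuity.
\end{proof}

\section{Linearity of geodesic graphs}\label{graphs}

For a real module $E$ of a compact Lie group with Lie algebra $\fr h$, put $\|x\|_E^2=-\operatorname{tr}_E(x^2)$ for $x\in\fr h$. This quantity is additive in $E$. The aim of this section is the following.

\begin{prop}\label{linear}
Let $V$ be a real module of a compact Lie group $H$ such that $\|x\|_V\ge\|x\|_{\fr h}$ for all $x\in\fr h$. Let $U:V\to V$ be an equivariant homogeneous quadratic map with $U(X)\in\fr hX$ for all $X$. Then $U(X)=\xi(X)X$ for an equivariant linear map $\xi:V\to\fr h$.
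\end{prop}

We will use the following part of Luna's slice theory.

\begin{theorem}[\cite{Lu}]\label{Luna}
Let $\mathbf V$ be a module of a complex reductive group $\mathbf H$. Every point of $\mathbf V\quo\mathbf H$ is the image of a unique closed orbit $\mathbf HX_0$, and the stabilizer $\mathbf R$ of $X_0$ is reductive. Let $\mathbf N=\mathbf N^{\mathbf R}\oplus\mathbf N'$ be an $\mathbf R$-stable complement to the tangent space of the orbit. The quotient has a finite stratification by locally closed subvarieties in which the stratum containing the image of $X_0$ has codimension $\dim\mathbf N'\quo\mathbf R$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{linear}]
Let $\mathbf H$ be the complexification of $H^0$ and put $\mathbf V=V^{\C}$. Fix an $\Ad_H$-invariant inner product on $\fr h$ and extend it complex bilinearly.

\emph{Step 1: a rational solution.} Let $\Omega\subseteq\mathbf V$ be the set of points $X$ whose stabilizer $\fr h^{\C}_X$ has minimal dimension and is non-degenerate. This set is invariant and Zariski open, and it contains the generic real points. Let $d$ be the maximal orbit dimension. The minors of order $d+1$ of the vectors $U(X)$ and $xX$, $x\in\fr h$, vanish on $V$ and hence on $\mathbf V$. So $U(X)\in\fr h^{\C}X$ on $\Omega$. For $X\in\Omega$ there is therefore a unique $\xi(X)\in\fr h^{\C}$ with
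\begin{equation}\label{xi}
\xi(X)X=U(X),\qquad \xi(X)\perp\fr h^{\C}_X.
\end{equation}
The map $\xi$ is rational. By uniqueness it is real, homogeneous of degree one, and equivariant under both $H$ and $\mathbf H$. It remains to show that $\xi$ is polynomial.

Let $D$ be the least common denominator of the coordinates of $\xi$, chosen real. The compact connected group $H^0$ multiplies $D$ by a real character, so $D$ is invariant. Suppose that $D$ is not constant. Then its zero set in $\mathbf V\quo\mathbf H$ is a hypersurface, and so meets a stratum of codimension at most one. By Theorem \ref{Luna}, there is a point $X_0$ with closed orbit such that
\[D(X_0)=0\quad\text{and}\quad\dim\mathbf N'\quo\mathbf R\le1.\]
We will show that $\xi$ extends holomorphically to a neighborhood of $X_0$. This is impossible at a zero of the least common denominator.

\emph{Step 2: the slice.} Moving $X_0$ in its orbit, we may assume that $\mathbf R$ is the complexification of $R=\mathbf R\cap H^0$. Let $\fr q$ be the orthogonal complement of its Lie algebra $\fr r$ in $\fr h$. Since $\mathbf V\cong\fr q^{\C}\oplus\mathbf N$, there is a real $R$-module $N=N^R\oplus N'$ with $V\cong\fr q\oplus N$ and $\mathbf N'\cong N'^{\C}$. For $x\in\fr r$ we obtain
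\begin{equation}\label{slice}
\|x\|_{N'}^2=\|x\|_V^2-\|x\|_{\fr h}^2+\|x\|_{\fr r}^2\ge\|x\|_{\fr r}^2.
\end{equation}
Write $\fr r=\fr r_0\oplus\fr r_1$ orthogonally, where $\fr r_0$ is the kernel of the action on $N'$.

The cohomogeneity of $R$ on $N'$ equals $\dim\mathbf N'\quo\mathbf R\le1$. So either $\fr r_1=0$, or $R^0$ is transitive on the unit sphere of $N'$. The connected linear groups transitive on spheres are listed in \cite[7.13]{Be}. Apart from $SO(2)$, each contains one of the following normal subgroups, on whose Lie algebra the ratio $\|x\|^2_{N'}/\|x\|^2_{\fr r}$ is as shown:
\[
\begin{array}{cccccc}
SO(n),\ n\ge3&SU(n),\ n\ge2&Sp(n)&\mathrm G_2&Spin(7)&Spin(9)\\[2pt]
1/(n-2)&1/n&1/(n+1)&1/4&1/5&2/7
\end{array}
\]
By \eqref{slice}, only three cases remain: $\fr r_1=0$, $\fr r_1=\so(2)$ on $\R^2$, and $\fr r_1=\so(3)$ on $\R^3$.

\emph{Step 3: extension across $X_0$.} Let $X=X_0+v$ with $v\in\mathbf N$ small. The map $(y,w)\mapsto yX+w$ is an isomorphism from $\fr q^{\C}\oplus\mathbf N$ onto $\mathbf V$. Hence $\fr h^{\C}_X=\fr r^{\C}_v$, and
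\[U(X)=\eta(v)X+w(v)\]
with holomorphic maps $\eta$ and $w$ into $\fr q^{\C}$ and $\mathbf N$. Since $\Omega$ is invariant, it contains $X$ for generic $v$. For such $v$ we have $w(v)\in\fr r_1^{\C}v\subseteq\mathbf N'$. We claim that $w(v)=\zeta(v)v$ for a holomorphic map $\zeta$ into $\fr r^{\C}$ with $\zeta(v)\perp\fr r_v^{\C}$ generically. Let $v'$ be the $\mathbf N'$-component of $v$.

If $\fr r_1=0$, then $w=0$ and we take $\zeta=0$.

If $\fr r_1=\so(3)$, the stabilizer of $v'$ in $\fr r_1^{\C}$ fixes $X$. It therefore fixes $U(X)$, and also $w(v)$. So for generic $v$, the vector $w(v)$ is parallel to $v'$. It also lies in $\fr r_1^{\C}v'$, which is orthogonal to $v'$. Again $w=0$ and we take $\zeta=0$.

If $\fr r_1=\so(2)$, choose coordinates $v'=(a,b)$ in which a generator $x$ of $\fr r_1^{\C}$ acts by $(a,b)\mapsto(a,-b)$. Then $w=(w_1,w_2)$ satisfies $bw_1+aw_2=0$. Hence $w=\phi\cdot(a,-b)$ with $\phi$ holomorphic. We take $\zeta=\phi x$, which is orthogonal to the generic stabilizer $\fr r_0^{\C}$. This proves the claim.

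Now $\eta(v)+\zeta(v)$ satisfies \eqref{xi} for generic $v$, so it equals $\xi(X_0+v)$. The map $(y,v)\mapsto\exp(y)(X_0+v)$ is a local biholomorphism from $\fr q^{\C}\times\mathbf N$ to $\mathbf V$ at the origin. By equivariance, $\xi$ extends holomorphically to a neighborhood of $X_0$, which is the desired contradiction.
\end{proof}

\section{Large ideals in compact Lie algebras}\label{large}

\subsection{The list}

Let $\fr g$ be compact and let $\fr s$ be a large ideal of $\fr h$. Every $\fr g_j$ to which $\fr s$ projects non-trivially contains a copy of the adjoint module of $\fr s$, and so contributes at least $\kappa_{\fr s}$ to $\kappa_{\fr g}$. Hence $\fr s$ lies in a single simple ideal, say $\fr g_1$. Let $\fr c$ be the centralizer of $\fr s$ in $\fr g_1$, and put
\[\fr k=\fr s\oplus\fr c,\qquad\fr p=\fr g_1\ominus\fr k,\]
where $\ominus$ denotes the orthogonal complement. The module $\fr p$ has no non-zero $\fr s$-fixed vector.

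\begin{prop}[{\cite[Proposition 3.5]{Lo}}]\label{Losev}
Up to isomorphism, the pairs $\fr s\subsetneq\fr g_1$ of compact simple Lie algebras with $\kappa_{\fr g_1}<2\kappa_{\fr s}$ on $\fr s$ are those in Table \ref{T2}.
\end{prop}

Losev states this for the complexifications, with the inequality written as $l_{\fr s}(\fr g_1/\fr s)<1$. The last two columns of the table are standard branching rules. Every special pair occurs in Table \ref{T2}.

\begin{table}[ht]
\caption{Large pairs. Each displayed summand of $\fr p$ is $\fr k$-irreducible or zero.}\label{T2}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{cllll}
\hline
&$(\fr g_1,\fr s)$&Range&$\fr c$&$\fr p$\\ \hline
a&$(\su(n+p),\su(n))$&$1\le p<n$&$\fr u(p)$&$\C^{n\times p}$\\
b&$(\spp(n+p),\spp(n))$&$1\le p\le n$&$\spp(p)$&$\HH^{n\times p}$\\
c&$(\so(n+p),\so(n))$&$1\le p<n-2$, $n+p\ge7$&$\so(p)$&$\R^{n\times p}$\\
d&$(\su(2n),\spp(n))$&$n\ge2$&$0$&irreducible\\
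e&$(\su(2n+1),\spp(n))$&$n\ge2$&$\fr u(1)$&$(\su(2n)\ominus\fr s)\oplus\C^{2n}$\\
f&$(\so(2n),\su(n))$&$n\ge5$&$\fr u(1)$&$\Lambda^2\C^n$\\
g&$(\so(2n+1),\su(n))$&$n\ge3$&$\fr u(1)$&$\Lambda^2\C^n\oplus\C^n$\\
h&$(\so(8+p),\fr{spin}(7))$&$1\le p\le3$&$\so(p)$&$\R^7\oplus\R^{8\times p}$\\
i&$(\so(7+p),\mathrm G_2)$&$0\le p\le2$&$\so(p)$&$\R^7\oplus\R^{7\times p}$\\
j&$(\mathrm F_4,\so(8))$&&$0$&$\R^8\oplus\R^8_+\oplus\R^8_-$\\
k&$(\mathrm F_4,\so(7))$&&$\so(2)$&$\R^{7\times2}\oplus\R^{8\times2}$\\
l&$(\mathrm E_6,\so(9))$&&$\so(2)$&$\R^9\oplus\R^{16\times2}$\\
m&$(\mathrm E_6,\so(10))$&&$\fr u(1)$&$\C^{16}$\\
n&$(\mathrm E_7,\mathrm E_6)$&&$\fr u(1)$&$\C^{27}$\\
o&\multicolumn{2}{l}{$(\mathrm E_7,\so(12))$, $(\mathrm E_8,\mathrm E_7)$}&$\spp(1)$&irreducible\\
p&\multicolumn{2}{l}{$(\mathrm G_2,\su(3))$, $(\mathrm F_4,\so(9))$, $(\mathrm E_6,\mathrm F_4)$}&$0$&irreducible\\ \hline
\end{tabular}
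\end{table}

\subsection{The special pairs}

The next result is equivalent to the existence part of \cite{CNN}. We include a direct verification.

\begin{prop}\label{exist}
Let $(\fr g_1,\fr s)$ be a pair in Table \ref{T1} and let $X\in\fr g_1\ominus\fr s$.

\emph{(i)} In rows 1--4, some element of $Z+\fr s$ commutes with $X$.

\emph{(ii)} If $B(\Phi X,X)$ is a form in the last column, with $\Phi$ symmetric, then some element of $\Phi X+\fr s$ commutes with $X$.
\end{prop}

\begin{proof}
We use the following observation:
\begin{itemize}
\item[$(*)$] given fewer than $d$ vectors in $\C^d$ and $t\in\R$, some element of $\su(d)$ multiplies all of them by $it$.
\end{itemize}
Indeed, the trace can be corrected on the orthogonal complement of their span. In the classical cases, $V$ or $v$ denotes the off-diagonal block of $X$.

\emph{Row 1.} Take $Z=i\diag(pI_n,-nI_p)$. By $(*)$, there is $\xi\in\su(n)$ with $\xi V=-(n+p)iV$. Then $Z+\xi$ commutes with $X$, because the upper left block of $X$ is scalar.

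\emph{Rows 2 and 6.} Let $J$ be the complex structure of $\R^{2n}=\C^n$. Then $X_{\so(2n)}=P+tJ$ with $P$ skew and antilinear. There is an orthogonal decomposition $\C^n=\HH^m\oplus\C^\epsilon$ with the following properties: $J$ is left multiplication by $i$, while $P$ is left multiplication by a real multiple of $j$ on each $\HH$ and is zero on $\C^\epsilon$. Right multiplications by imaginary quaternions on the summands $\HH$ belong to $\su(n)$ and commute with $P$ and $J$. Let $J'$ be $J$ on $\HH^m$ and zero on $\C^\epsilon$. Comparing traces gives $J'\in(1-\epsilon/n)J+\fr s$.

In row 2, the element $n(J-J')\in J+\fr s$ commutes with $X$. In row 6, the element $P+tJ'\in\Phi X+\fr s$ acts on the $a$-th summand $\HH$ as left multiplication by an imaginary quaternion $u_a$. For each non-zero component $v_a$ of $v$, add right multiplication by $-v_a^{-1}u_av_a$ on that summand. The result commutes with $P+tJ$ and annihilates $v$, so it commutes with $X$.

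\emph{Row 3.} The Hermitian symmetric pair $(\fr g_1,\fr k)$ has rank two. After conjugation by $Spin(10)U(1)$, the vector $X_{\fr p}\in\C^{16}$ lies in the sum of the root spaces of two strongly orthogonal roots. We may take their $\so(10)$-weights to be $\frac12(1,1,1,1,1)$ and $\frac12(1,-1,-1,-1,-1)$. The first coordinate vector of the Cartan subalgebra of $\so(10)$ acts on both spaces by the same non-zero scalar, and so does $Z$. This gives (i).

\emph{Row 4.} Take $Z=i\diag(I_{2n},-2n)$ and put $P=X_{\su(2n)}$. There is a decomposition of $\C^{2n}$ into quaternionic lines $\C^2$, on each of which $P$ is an imaginary scalar. The subalgebra $\su(2)^n\subseteq\fr s$ commutes with $P$ and $Z$. Apply $(*)$ in each $\C^2$. We obtain $\xi,\xi'\in\su(2)^n$ with $\xi v=-(2n+1)iv$ and $\xi'v=-Pv$. Then $Z+\xi$ and $P+\xi'$ commute with $X$.

\emph{Row 5.} Put $y=X_{\spp(1)}$. Since $Sp(n)$ is transitive on spheres, there is $\xi\in\spp(n)$ with $\xi v=vy$. Then $y+\xi$ commutes with $X$.

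\emph{Rows 7--9.} By triality, in row 9 it suffices to treat the standard $\so(7)$. Put $P=\Phi X$, which lies in the summand $\R^7$ of $\fr p$, and assume $P\ne0$. In row 7, the centralizer of $P$ in $\fr s$ is $\su(4)$, and $P$ is an imaginary scalar on $\R^8=\C^4$. In rows 8 and 9 the centralizer is $\su(3)$, and on $\R^7=\R\oplus\C^3$ the operator $P$ is zero on $\R$ and an imaginary scalar on $\C^3$. The block $V$ has at most three columns in the first case and at most two in the second. By $(*)$, there is $\xi$ in the centralizer with $(P+\xi)V=0$. Then $P+\xi$ commutes with $X$.
\end{proof}

\subsection{Two lemmas on the module $\fr p$}

\begin{lemma}\label{top}
For every pair in Table \ref{T2}, each element of $\Q(\fr g_1,\fr k)$ is the restriction to $\fr p$ of a linear combination of $|X|^2$ and of the forms attached to the pair in Table \ref{T1}, if any.
\end{lemma}

\begin{proof}
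The elements of $\Q(\fr g_1,\fr k)$ are $\fr k$-invariant, which settles the cases where $\fr p$ is irreducible.

In rows (e), (g), (h), and in row (i) with $p=2$, there are two inequivalent summands. The attached form vanishes on the second and not on the first, so together with $|X|^2$ it spans all invariant forms.

In row (i) with $p=1$ we have $\fr p=\R^7\otimes\R^2$, and invariant forms correspond to quadratic forms on $\R^2$. The three attached forms correspond to the squares of three pairwise independent linear forms, so they span.

In row (j) the summands $\fr p_1,\fr p_2,\fr p_3$ are inequivalent, so $C$ is a scalar $\lambda_a$ on each $\fr p_a$. For $X_a\in\fr p_a$, condition \eqref{GO} gives $(\lambda_1-\lambda_2)[X_1,X_2]\in\fr p_1\oplus\fr p_2$. Since $[\fr p_1,\fr p_2]=\fr p_3$, we get $\lambda_1=\lambda_2$. Likewise $\lambda_2=\lambda_3$.

In rows (k) and (l), write $\fr p=\fr p_1\oplus\fr p_2$ as in the table. The subalgebra $\fr u=\fr k\oplus\fr p_1$ is $\so(9)$ or $\so(10)\oplus\fr u(1)$, and $\fr p_2$ is its spin or half-spin module. Suppose that $\Q(\fr g_1,\fr k)$ contains a form not proportional to $|X|^2$. Then it contains $|X_{\fr p_1}|^2$, and \eqref{GO} gives $[X_1,X_2]\in[\fr k,X_2]$ for all $X_a\in\fr p_a$. So every $\fr k$-invariant polynomial on $\fr p_2$ is $\fr u$-invariant. Identify $\fr p_2=\R^{d\times2}$ with $\C^d$, where $d=8$ or $16$. The polynomial $|\sum z_a^2|^2$ is $\fr k$-invariant. It is not invariant under $Spin(9)$, which is transitive on $S^{15}$. Nor is it invariant under $Spin(10)$. Otherwise that group would preserve the quadric $\sum z_a^2=0$, and hence the form $\sum z_a^2$, whereas the half-spin module is not self-dual. This contradiction completes the proof.
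\end{proof}

Decompose $\fr c=\fr e\oplus\fr d$ orthogonally into ideals, where
\[
\fr e=\begin{cases}\R Z&\text{for the pairs in rows 1--4 of Table \ref{T1},}\\ \spp(1)&\text{for the pairs in row 5 of Table \ref{T1},}\\ 0&\text{for all other pairs.}\end{cases}
\]
For $X\in\fr p$, put $\fr c(X)=\{f\in\fr c:[f,X]\in[\fr s,X]\}$.

\begin{lemma}\label{stab}
\emph{(i)} In rows \emph{(a)} and \emph{(b)} of Table \ref{T2}, for every orthonormal basis of $\C^p$ or $\HH^p$ there is $X\in\fr p$ such that all elements of $\fr c(X)$ are diagonal in this basis.

\emph{(ii)} In the other rows, either $\fr d=0$, or $\fr c(X)=0$ for some $X\in\fr p$.
\end{lemma}

\begin{proof}
If a polynomial map $\phi$ from $\fr p$ to a $\fr c$-module is $\fr s$-invariant and $\fr c$-equivariant, then $\fr c(X)$ annihilates $\phi(X)$.

In rows (a) and (b) take $\phi(X)=X^*X$. Since $p\le n$, we can make this matrix diagonal in the given basis, with distinct real entries. This proves (i). In rows (c), (h), (i), (k) and (l), apply the same map to the last summand of $\fr p$. A real skew matrix that commutes with a symmetric matrix of simple spectrum is zero, so $\fr c(X)=0$ for suitable $X$.

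In rows (f) and (g) with $n$ even, let $\phi$ be the Pfaffian on $\Lambda^2\C^n$. In row (g) with $n=2m+1$, take $\phi(P,v)=P^m\wedge v$. In row (n), take the cubic invariant of $\mathrm E_6$. In each case $\fr c=\fr u(1)$ acts on the values of $\phi$ with non-zero weight, so $\fr c(X)=0$ whenever $\phi(X)\ne0$.

In row (o), $(\fr g_1,\fr k)$ is the symmetric pair EVI or EIX, and $\fr c(X)$ is the projection to $\fr c$ of the centralizer of $X$ in $\fr k$. For regular $X$ this centralizer is $\su(2)^3$ or $\so(8)$, given by the black nodes of the Satake diagram \cite[Chapter X]{Hel}. Each of its simple ideals therefore has Dynkin index one in $\fr g_1$. The index is additive over the projections to $\fr s$ and $\fr c$, so each such ideal lies in $\fr s$ or in $\fr c$. The latter is impossible, since non-zero elements of $\fr c$ act invertibly on $\fr p$. Thus $\fr c(X)=0$.

In all remaining cases $\fr d=0$.
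\end{proof}

\section{Reduction along a large ideal}\label{reduction}

We begin with a lemma on matrices.

\begin{lemma}\label{matrix}
Let $\fr d=\su(p)$ or $\spp(p)$ with $p\ge2$, let $\fr a$ be a subalgebra, and put $\fr b=\fr d\ominus\fr a$. For every $Y$ in an open dense subset of $\fr b$, there is an orthonormal basis of $\C^p$ or $\HH^p$ such that every diagonal $f\in\fr d$ commuting with $Y$ belongs to $\fr a$.
\end{lemma}

\begin{proof}
We may assume that $\fr b\ne0$. Let $\fr d=\su(p)$ and $Y\ne0$. Each off-diagonal entry of $Y$ is a non-zero analytic function of the basis, so in a generic basis none of them vanishes. Then $f$ is scalar, and so $f=0$.

Let $\fr d=\spp(p)$. Every $Y$ is conjugate to $\diag(iy_1,\dots,iy_p)$ with $y_a\ge0$. The matrices $Y$ and $Y^3$ are independent over $\R$ exactly when two of the $y_a$ are distinct and non-zero.

\emph{Case I: $Y$ and $Y^3$ are independent for some $Y\in\fr b$.} Then this holds on an open dense subset of $\fr b$. For such $Y$, consider the imaginary quaternions
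\[v^*Yv=\sum y_a\bar v_aiv_a,\qquad v^*Y^3v=-\sum y_a^3\bar v_aiv_a.\]
They are independent for some unit vector $v$, hence for generic $v$. Choose an orthonormal basis of such vectors. Each diagonal entry of $f$ commutes with the corresponding entries of $Y$ and $Y^3$. An imaginary quaternion commuting with two independent imaginary quaternions is zero, so $f=0$.

\emph{Case II: $Y^3\in\R Y$ for all $Y\in\fr b$.} Let $r$ be the maximal rank of an element of $\fr b$. The elements of rank $r$ form an open dense subset, and we let $Y$ be one of them. In a suitable basis $Y=\diag(iyI_r,0)$. Its centralizer is the orthogonal sum $\R Y\oplus\fr t$, where $\fr t=\su(r)\oplus\spp(p-r)$ is the derived algebra of the centralizer.

We first show that $\fr t\subseteq\fr a$, by the argument of Duflo and Vergne \cite{DuVe}. Let $f_1,f_2$ commute with $Y$, and let $Y'\in\fr b$. For small $t$ the centralizers of $Y+tY'$ have constant dimension, so $f_1$ extends to a smooth curve $f_1(t)$ with $[f_1(t),Y+tY']=0$. Differentiating at $t=0$ and pairing with $f_2$ gives $B([f_1,Y'],f_2)=0$. Hence $[f_1,f_2]\perp\fr b$, as required.

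Next we show that $r=2$. If $r\ge3$, let $E\subset\spp(r)$ consist of the matrices $jS$ with $S$ complex symmetric. If $r=1$, let $E\cong\HH^{p-1}$ be the off-diagonal block. In both cases $E$ is an irreducible $\fr t$-module occurring once in $\fr d$, so $E\subseteq\fr a$ or $E\subseteq\fr b$. The first inclusion is impossible, because $E=[Y,E]$ and $[Y,\fr a]\subseteq\fr b$. So $E\subseteq\fr b$. For $r\ge3$, this puts $\diag(j,2j,0,\dots,0)$ in $\fr b$, contrary to the assumption of Case II. For $r=1$, it puts elements of rank two in $\fr b$, contrary to the choice of $r$.

Thus $r=2$, and in another orthonormal basis $Y=\left(\begin{smallmatrix}0&-y\\y&0\end{smallmatrix}\right)\oplus0$. A diagonal $f$ is orthogonal to $Y$. If it also commutes with $Y$, then $f\in\fr t\subseteq\fr a$.
\end{proof}

Now let $G$ be compact and let $\fr s\subsetneq\fr g_1$ be a large ideal of $\fr h$. We keep the notation of Section \ref{large}. Put $\fr g'=\fr g\ominus\fr g_1$ and write $\fr h=\fr s\oplus\fr l$. Then $\fr l\subseteq\fr c\oplus\fr g'$, and
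\[\fr m=\fr p\oplus\fr n,\qquad\text{where }\fr n=(\fr c\oplus\fr g')\ominus\fr l.\]
Set
\[\fr g_0=\fr e\oplus\fr g',\qquad\fr h_0=\fr h\cap\fr g_0=\fr l\cap\fr g_0.\]
These are the Lie algebras of closed subgroups of $G$, and $\fr h_0$ is an ideal of $\fr h$. The projection of $\fr n$ to any subspace $\fr u\subseteq\fr c\oplus\fr g'$ is $\fr u\ominus(\fr l\cap\fr u)$.

\begin{prop}\label{descent}
If $q\in\Q(\fr g,\fr h)$ vanishes on $\fr p$, then there is $q_0\in\Q(\fr g_0,\fr h_0)$ such that $q(X)=q_0(X_{\fr g_0})$ for all $X\in\fr m$.
\end{prop}

\begin{proof}
Let $C$ be the endomorphism of $q$. It commutes with $\fr s$, and $\fr n$ is the space of $\fr s$-fixed vectors in $\fr m$. So $C\fr n\subseteq\fr n$ and $C\fr p=0$.

Apply \eqref{GO} to $X+Y$, with $X\in\fr p$ and $Y\in\fr n$. We obtain $F\in CY+\fr l$ and $\xi\in\fr s$ such that $[F+\xi,X+Y]=0$. The components of this equation in $\fr c\oplus\fr g'$ and in $\fr p$ give
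\begin{equation}\label{F}
[F,Y]=0,\qquad F_{\fr c}\in\fr c(X).
\end{equation}

We claim that for every $Y$ in a dense subset of $\fr n$, a suitable choice of $X$ forces $F_{\fr d}\in\fr l$. Outside rows (a) and (b), this follows from Lemma \ref{stab}(ii). In those two rows with $p=1$ we have $\fr d=0$. If $p\ge2$, then $\fr d=\su(p)$ or $\spp(p)$. Apply Lemma \ref{matrix} with $\fr a=\fr l\cap\fr d$. Since $Y\mapsto Y_{\fr d}$ maps $\fr n$ onto $\fr b$, the lemma provides a basis for $Y_{\fr d}$ whenever $Y$ is in a dense subset of $\fr n$. Choose $X$ for this basis by Lemma \ref{stab}(i). By \eqref{F}, the matrix $F_{\fr d}$ is diagonal and commutes with $Y_{\fr d}$. Hence it lies in $\fr l$, and the claim follows.

The subspaces $\fr d$ and $\fr g_0$ are complementary ideals of $\fr c\oplus\fr g'$. So for these $Y$, the element $F_0=F-F_{\fr d}$ satisfies
\[F_0\in\fr g_0\cap(CY+\fr l),\qquad[F_0,Y_{\fr g_0}]=0.\]
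In particular,
\begin{equation}\label{grad}
B(CY,Y')=B(F_0,Y'_{\fr g_0})\quad\text{for all }Y'\in\fr n.
\end{equation}
By density, \eqref{grad} shows that $C$ annihilates $\fr n\cap\fr d$. This is the kernel of the projection from $\fr n$ onto $\fr m_0=\fr g_0\ominus\fr h_0$. Hence $q(X)=q_0(X_{\fr g_0})$ on $\fr m$ for a quadratic form $q_0$ on $\fr m_0$.

Let $C_0$ be the endomorphism of $q_0$. By \eqref{grad}, $F_0\in C_0Y_{\fr g_0}+\fr h_0$, and $F_0$ commutes with $Y_{\fr g_0}$. So $C_0$ satisfies \eqref{GO} on a dense subset of $\fr m_0$. By Lemma \ref{basic}(iii), $q_0\in\Q(\fr g_0,\fr h_0)$.
\end{proof}

\section{Proof of the main results}\label{proof}

\subsection{Proof of Theorem \ref{index}}

Naturally reductive metrics are geodesic orbit by Proposition \ref{geolemma}. Conversely, let $g$ be a g.o. metric and fix an invariant complement $\fr m$. Define an equivariant quadratic map $U:\fr m\to\fr m$ by
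\[g(U(X),Y)_o=g([X,Y]_{\fr m},X)_o.\]
Since $\fr h$ acts by skew operators, \eqref{KV} is equivalent to $[\xi(X),X]=U(X)$. Thus $U$ is tangent to the orbits.

For $x\in\fr h$ we have $\|x\|_{\fr m}^2-\|x\|_{\fr h}^2=\kappa_{\fr g}(x,x)-2\kappa_{\fr h}(x,x)$. This invariant form is non-negative on each simple ideal of $\fr h$ by hypothesis. It is non-negative on the center, where $\|x\|_{\fr h}=0$. These ideals are mutually orthogonal for every invariant form, so the form is non-negative on $\fr h$. Proposition \ref{linear} now gives a linear equivariant geodesic graph, and $g$ is naturally reductive.

For sharpness, take $SU(2n-1)/SU(n)$ with $n\ge2$. Here $\kappa_{\fr g}=(2-\frac1n)\kappa_{\fr h}$ on $\fr h$. The metric with dual form $|X|^2+B(Z,X)^2$ is geodesic orbit by Proposition \ref{exist}(i). It is not naturally reductive, by Proposition \ref{Kostant}. \qed

\subsection{Proof of Theorem \ref{main}}

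Let $\mathcal F$ be the space of restrictions to $\fr m$ of the forms \eqref{form}. By \eqref{GO} and Lemma \ref{basic}(i), it suffices to prove that $\Q(\fr g,\fr h)=\mathcal F$. Both sides depend only on the Lie algebras, so we may assume that $H$ is connected.

We first show that $\mathcal F\subseteq\Q(\fr g,\fr h)$. A form $B(\Phi X,X)$ on $\fr g$, with $\Phi$ symmetric, restricts to an element of $\Q(\fr g,\fr h)$ if for each $X\in\fr m$ some element of $\Phi X+\fr h$ commutes with $X$. For $|X_{\fr g_j}|^2$, the element $X_{\fr g_j}$ itself does. If $\fr s\subset\fr g_j$ is special and $X\in\fr m$, then $X_{\fr g_j}\perp\fr s$, and an element of $\fr g_j$ commuting with $X_{\fr g_j}$ commutes with $X$. So Proposition \ref{exist}(ii) handles the forms $f_{\fr s}$. By Proposition \ref{exist}(i) and linearity, for every $W\in\fr v$ some element of $W+\fr h$ commutes with $X$. This handles $\beta(X_{\fr v})$, whose endomorphism takes values in $\fr v$.

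We prove the reverse inclusion by induction on $\dim\fr g$. Let $q\in\Q(\fr g,\fr h)$.

Suppose that $\fr h$ has no large ideal. After adding a multiple of $|X|^2$, we may assume that $q$ is positive definite. It is then the dual form of a g.o. metric. This metric is naturally reductive by Theorem \ref{index}, so $q\in\mathcal F$ by Proposition \ref{Kostant}.

Now let $\fr s\subseteq\fr g_1$ be a large ideal. If $\fr s=\fr g_1$, we delete this ideal from $\fr g$ and $\fr h$ and apply the induction hypothesis. Otherwise $(\fr g_1,\fr s)$ is in Table \ref{T2}. Since $\fr h\subseteq\fr k\oplus\fr g'$, Lemma \ref{basic}(ii) gives
\[q|_{\fr p}\in\Q(\fr g,\fr k\oplus\fr g')=\Q(\fr g_1,\fr k).\]
By Lemma \ref{top}, we can subtract an element of $\mathcal F$ from $q$ so that it vanishes on $\fr p$. Proposition \ref{descent} then gives $q(X)=q_0(X_{\fr g_0})$ with $q_0\in\Q(\fr g_0,\fr h_0)$. Since $\dim\fr g_0<\dim\fr g$, the form $q_0$ is the restriction of a form \eqref{form} for $(\fr g_0,\fr h_0)$.

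It remains to see that each term of that form is allowed for $(\fr g,\fr h)$.
\begin{itemize}
\item The simple ideals of $\fr g_0$ are $\fr g_2,\dots,\fr g_k$ and, in row 5 of Table \ref{T1}, the ideal $\fr e=\spp(1)$. In that row, $|X_{\fr e}|^2$ is the form attached to $\fr s$.
\item The center of $\fr g_0$ is $\fr z\oplus\R Z$ in rows 1--4 and is $\fr z$ otherwise. It is contained in $\fr v$.
\item No special ideal of $\fr h_0$ lies in $\fr e$, so each one lies in some $\fr g_j$ with $j\ge2$. Since $\fr h_0$ is an ideal of $\fr h$, it is also a special ideal of $\fr h$, with the same vector and forms.
\end{itemize}
Hence $q\in\mathcal F$. \qed

\subsection{Proof of Corollary \ref{nospecial}}

When there is no special ideal, $\fr v=\fr z$ and the forms \eqref{form} are $\Ad$-invariant. The first assertion follows from Proposition \ref{Kostant}. Under the additional hypotheses, $\fr z=0$ and $\fr m\cap\fr g_j\ne0$ for all $j$. Positivity of $q_g$ then gives $c_j>0$. So $g$ is the normal metric induced by $\sum c_j^{-1}B|_{\fr g_j\times\fr g_j}$. \qed

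\subsection{Proof of Corollary \ref{noncompact}}

Choose a Cartan involution of $\fr g$ that fixes $\fr h$ pointwise, and let $\fr g^*$ be the corresponding compact dual. The subgroup of its adjoint group with Lie algebra $\fr h$ is the image of $H^0$, so it is compact. The spaces $\fr m$ and $\fr g^*\ominus\fr h$ are two real forms of $\fr m^{\C}$.

By Lemma \ref{tangent}, condition \eqref{GO} on either real form is equivalent to the following: the map $X\mapsto[CX,X]$ takes values in $\fr m^{\C}$ and annihilates all $\fr h$-invariant polynomials on $\fr m^{\C}$. These are linear equations in $C$, defined over each of the two real forms. Their complex solutions therefore form the space $\Q(\fr g^*,\fr h)\otimes\C$, which is described by Theorem \ref{main}. \qed

\end{document}
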